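\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\g{\mathfrak{g}}
\newcommand\e{\mathfrak{e}}
\newcommand\z{\mathfrak{z}}
\newcommand\m{\mathfrak{m}}
\newcommand\n{\mathfrak{n}}
\newcommand\cU{\mathcal{U}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cF{\mathcal{F}}
\newcommand\ol{\overline}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\SL{\operatorname{SL}}
\newcommand\supp{\operatorname{supp}}

\begin{document}

\title[Orbit closures on homogeneous spaces]{Orbit closures on homogeneous spaces: groups whose Zariski closure is generated by unipotents}
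\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{Primary 22F30; Secondary 37A17, 37H15, 60B15}
\keywords{Orbit closures, stationary measures, homogeneous spaces, Lyapunov exponents}

\begin{abstract}
Given a connected real Lie group $G$, a lattice $\Lambda$ and a subgroup $\Gamma<G$ such that the Zariski closure of $\Ad\Gamma$ is generated by unipotent elements, we prove that every $\Gamma$-orbit closure in $G/\Lambda$ is a homogeneous subspace of finite volume. This answers a question of Shah and Margulis. When the Zariski closure is perfect, we also prove that the ergodic stationary measures of compactly supported random walks are invariant and homogeneous, and that these walks equidistribute on average from every starting point. These results extend theorems of Ratner, Shah and Benoist--Quint.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected real Lie group with Lie algebra $\g$, let $\Lambda<G$ be a lattice and put $X=G/\Lambda$. A \emph{homogeneous subspace} of $X$ is a closed orbit $Y$ of a closed subgroup of $G$ that carries a probability measure $\nu_Y$ invariant under this subgroup. The measure $\nu_Y$ is also called homogeneous. We say that $Y$ is \emph{$\Gamma$-ergodic} if $\Gamma<G$ preserves $\nu_Y$ and acts ergodically. Ratner \cite{Ra1,Ra2} proved that the ergodic measures and the orbit closures of a connected group generated by $\Ad$-unipotent elements are homogeneous. Shah \cite{Sh} extended her work to disconnected groups.

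These theorems need unipotent elements in $\Gamma$ itself. Write $H_\Gamma$ for the Zariski closure of $\Ad\Gamma$ in $\operatorname{GL}(\g)$, and say that it is \emph{generated by unipotents} if its unipotent elements generate a Zariski dense subgroup. Shah \cite[end of \S 1]{Sh} asked for the invariant measures and orbit closures of $\Gamma$ under this hypothesis alone; see also Margulis \cite{Ma} and the survey \cite{BQi}. Benoist and Quint \cite{BQ1,BQ2,BQ3} gave the answer when $H_\Gamma$ is semisimple and, for orbit closures, $\Gamma$ is compactly generated. They did so by studying random walks.

The purpose of this article is to answer the question with no further assumption on $\Gamma$. The adjoint action is then no longer completely reducible, and we handle it with the approach of Aoun--Sert \cite{AS} to reducible random matrix products.

For a probability measure $\mu$ on $G$, let $\Gamma_\mu$ be the closed group generated by $\supp\mu$. A probability measure $\nu$ on $X$ is \emph{$\mu$-stationary} if $\mu*\nu=\nu$, and \emph{ergodic} if it is extremal among such measures. An algebraic group is \emph{perfect} if its Lie algebra equals its derived algebra.

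\subsection{Perfect case}
Our first result concerns random walks.

\begin{theorem}[Perfect case: stiffness and equidistribution]\label{thm.perfect}
Let $\mu$ be a compactly supported probability measure on $G$ such that $H_{\Gamma_\mu}$ is perfect and generated by unipotents.
\begin{enumerate}
\item Every ergodic $\mu$-stationary probability measure on $X$ is $\Gamma_\mu$-invariant and homogeneous.
\item For every $x\in X$, the set $Y=\ol{\Gamma_\mu x}$ is a $\Gamma_\mu$-ergodic homogeneous subspace, and $\frac1N\sum_{n<N}\mu^{*n}*\delta_x\to\nu_Y$.
\end{enumerate}
\end{theorem}

Perfectness cannot simply be dropped from (2), because unipotent random walks need not be recurrent \cite{Br}.

\subsection{General case}
The following is our main result.

\begin{theorem}[Orbit closures]\label{thm.closure}
Let $\Gamma$ be any subgroup of $G$ such that $H_\Gamma$ is generated by unipotents. Then, for every $x\in X$, the closure $\ol{\Gamma x}$ is a $\Gamma$-ergodic homogeneous subspace of $X$.
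\end{theorem}

Its proof uses the corresponding statement for measures.

\begin{theorem}[Invariant measures]\label{thm.invariant}
For $\Gamma$ as in Theorem \ref{thm.closure}, every $\Gamma$-invariant ergodic probability measure on $X$ is homogeneous.
\end{theorem}

\subsection{Comments on earlier work and on the proofs}
In the semisimple case, B\'enard--de Saxc\'e \cite{BS} weakened compact support to a finite first moment. Beyond that case, the closest work is the preprint of Eskin--Lindenstrauss \cite{EL}. It classifies stationary measures, for any discrete $\Lambda$ and with a finite first moment, under additional conditions on $\mu$ such as uniform expansion on an invariant complement to the isometric directions. It therefore overlaps with Theorem \ref{thm.perfect}(1). To our knowledge it also treats invariant measures, and we claim no priority for Theorem \ref{thm.invariant}.

Prohaska--Sert--Shi \cite{PSS} deduced from \cite{EL} the orbit closures for expanding measures on a semisimple group. Such measures generate epimorphic subgroups, so their class meets ours only in the semisimple case. The main new statements here are Theorems \ref{thm.closure} and \ref{thm.perfect}(2). We use the theory of unipotent flows, but not the measure classifications of \cite{BQ2} or \cite{EL}.

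The idea taken from \cite{AS} is to replace an invariant splitting by the Furstenberg--Kifer--Hennion filtration, and to regard each slower subspace as the fibre of an affine bundle over the faster quotient. It enters in two ways.
\begin{itemize}
\item Domination makes the walk forget its position in the fibre. The top directions of the successive quotients thus have canonical lifts, and these lifts give the direction of the drift in \S\ref{sec.stationary}.
\item When the fibre consists of fixed vectors, the affine cocycle is a translation bounded by the size of the base vector. A Lipschitz cutoff in the fibre therefore costs only a constant in a Foster--Lyapunov inequality. This replaces the missing invariant complement in \S\ref{sec.recurrence}.
\end{itemize}

The exponential drift, and the way it is combined with Ratner's theorem, are due to Benoist--Quint. The lifted directions are the inert subspaces of \cite{EMi,EL}. In place of the local limit theorem of \cite{BQ2} and the synchronization arguments of \cite{EL}, we use an entropy estimate in the spirit of \cite{KV}. Our height functions are modelled on those of \cite{EMa,BQr,EMM}, and \S\ref{sec.cyclic} adapts the linearization method of Dani--Margulis \cite{DM}.

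Section \ref{sec.examples} gives examples and Section \ref{sec.prelim} collects preliminaries. Theorem \ref{thm.perfect} is proved in Sections \ref{sec.recurrence}--\ref{sec.isolation}, and Theorems \ref{thm.closure} and \ref{thm.invariant} in Section \ref{sec.general}.

\section{Examples}\label{sec.examples}

\begin{example}[No unipotent element, no semisimplicity]
Attach translation parts to the generators of a Schottky subgroup of $\SL_2(\R)$, so that they have no common fixed point in $\R^2$. The resulting group is Zariski dense in $\SL_2(\R)\ltimes\R^2<\SL_3(\R)$ and has no non-trivial unipotent element. All three theorems apply to it on $\SL_3(\R)/\Lambda$.
\end{example}

\begin{example}[No invariant complement]
Let $\Gamma$ be Zariski dense in the stabilizer of a non-zero vector in $\operatorname{Sp}_4(\R)$. This stabilizer is perfect and has a one-dimensional centre. Hence the $\Gamma$-fixed vectors of $\g$ have no invariant complement.
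\end{example}

\begin{example}[New families]
Let $\SL_2(\Z)\ltimes\Z^2$ act on $\mathbb T^2\times\mathbb T$, a fibre of the space of affine lattices in $\R^3$, by $(x,t)\mapsto(gx+tb,t)$. The tori $\mathbb T^2\times\{t\}$ are ergodic. In contrast with the semisimple case, this continuous family does not come from the centralizer.
\end{example}

\section{Preliminaries}\label{sec.prelim}

Until the end of \S\ref{sec.isolation}, $\mu$ is as in Theorem \ref{thm.perfect}, $H=H_{\Gamma_\mu}$, and $Pf(x)=\int f(gx)\,d\mu(g)$. Representations are real, algebraic and equipped with Euclidean norms, and we omit $\Ad$ from the notation. Routine verifications of measurability are left out.

\subsection{The Furstenberg--Kifer--Hennion filtration}

\begin{lemma}\label{lem.fkh}
A representation $V$ of $H$ has invariant subspaces $V=F_1\supsetneq\dots\supsetneq F_{k+1}=V^H$ and exponents $\beta_1>\dots>\beta_k>0$ with the following properties.
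\begin{enumerate}
\item Each $v\in F_i\setminus F_{i+1}$ almost surely grows with exponent $\beta_i$. In particular, a stationary probability measure on $V/\pm1$ is carried by $V^H/\pm1$.
\item For every small $\delta>0$ there are $C,c>0$ such that, for $i\le k$,
\[
\int d(gv,F_{i+1})^{-\delta}\,d\mu^{*n}(g)\le Ce^{-cn}d(v,F_{i+1})^{-\delta}.
\]
\item Put $\|v\|_t=\max\big(\|v\|,\max_{i\le k}e^{t\beta_i}d(v,F_{i+1})\big)$. Uniformly in $t\ge0$, a given equivariant linear map is bounded for these norms, and $\|v\otimes v'\|_t\asymp\|v\|_t\|v'\|_t$ in a given tensor product.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H$ is perfect, a non-trivial representation has a non-trivial irreducible subquotient. That subquotient is strongly irreducible, unimodular and unbounded, so its top exponent is positive \cite{F}. Hence $V^H$ is the largest invariant subspace with non-positive exponent, and (1) is the theorem of \cite{FK,He}.

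By \cite[Corollaries 3.3 and 3.4]{AS}, there is $n$ such that $\int\log(\|gv\|/\|v\|)\,d\mu^{*n}\ge1$ for all non-zero $v\in V/F_{i+1}$. A Taylor expansion in $\delta$ and iteration give (2).

For (3), let $D_t$ multiply $F_i\ominus F_{i+1}$ by $e^{t\beta_i}$ and fix $V^H$, so that $\|v\|_t\asymp\|D_tv\|$. An equivariant map $A$ does not increase exponents, so $D_tAD_t^{-1}$ is bounded. The exponent of $v\otimes v'$ is the sum of those of $v$ and $v'$. Hence the bilinear maps $B_t(v,v')=D_t(D_t^{-1}v\otimes D_t^{-1}v')$ converge to a graded map $B_\infty$ that vanishes on no pair of non-zero homogeneous vectors. Considering top components, we see that it vanishes on no pair of non-zero vectors. Compactness of $[0,\infty]$ and of the unit spheres concludes the proof.
\end{proof}

\subsection{Homogeneous subspaces}\label{sec.subspaces}
Give $X$ the metric induced by a right-invariant Riemannian metric on $G$. For a homogeneous subspace $Y$, let $M_Y$ be its stabilizer and $\m_Y$ the Lie algebra of $M_Y$. Then $Y$ is a finite union of $M_Y^\circ$-orbits and $\nu_Y$ is its normalized volume. Define $p_Y\in\bigwedge^{\dim Y}\m_Y$, up to sign, by $\|p_Y\|=\operatorname{vol}(Y)$. We have $p_{gY}=\pm gp_Y$.

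For $p=p_Y$, put $N_p=\{g\in G:gp=\pm p\}$. The translates of $Y$ with vector $\pm p$ form the space
\begin{equation}\label{eq.quotient}
N_p/M_Y=G'/\Lambda',\qquad G'=N_p/M_Y^\circ,\quad\Lambda'=M_Y/M_Y^\circ,
\end{equation}
and $\Lambda'$ is discrete. The fixed points of a subgroup $\Delta<N_p$ in this space form a closed set. In that set, the orbits of the identity component of the centralizer of $\Delta$ in $G'$ are open. Indeed, if $y$ and $\exp(w)y$ are fixed and $w$ is small, then $w$ is fixed by any prescribed finite subset of $\Delta$.

\begin{lemma}\label{lem.plaques}
Let $Y_j,Y_j'$ be homogeneous subspaces of bounded volume, invariant under a group $\Delta$, with $\dim(\m_{Y_j}\cap\m_{Y_j'})\le k$. If $y_j\in Y_j\cap Y'_j$ converges to $y$, then $\ol{\Delta y}$ has Hausdorff dimension at most $k$.
\end{lemma}

\begin{proof}
Fix a compact set $K$ and a small ball $B\subset\g$. By the volume bound, $Y_j\cap K$ is covered by boundedly many plaques $\exp(\m_{Y_j}\cap B)z$, and similarly for $Y'_j$. The intersection of two such plaques lies in a set $\exp(\m_{Y_j}\cap\m_{Y'_j}\cap3B)z$. Along a subsequence these sets converge to finitely many compact plaques of dimension at most $k$. The limits cover the part of $\ol{\Delta y}$ in the interior of $K$.
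\end{proof}

\subsection{Unipotent flows}
We will use the following known results.

\begin{theorem}\label{thm.known}\leavevmode
\begin{enumerate}
\item[(a)] \textup{(\cite{Ra1}, \cite[Theorem 1.1]{Sh})} On the quotient of a Lie group by a closed subgroup, every ergodic invariant probability measure of a group generated by $\Ad$-unipotent elements is homogeneous.
\item[(b)] \textup{(\cite{Ra2}, \cite[Proposition 2.1 and Theorem 3.4]{DM}; see \cite[\S 2]{Sh})} Let $W<G$ be generated by $\Ad$-unipotent one-parameter subgroups and let $x=g\Lambda$. Then $Y=\ol{Wx}$ is homogeneous, $g^{-1}Y$ belongs to a fixed countable set, and $N_{p_Y}x$ is closed. If $W$ is a one-parameter group, the orbit equidistributes towards $\nu_Y$.
\item[(c)] \textup{(\cite[Theorem 1]{DM})} Let $(u_t)$ be an $\Ad$-unipotent flow on the quotient of a connected Lie group by a discrete subgroup. Let $\mathcal S$ be the union of the proper $(u_t)$-invariant homogeneous subspaces. For $y\notin\mathcal S$ and $\epsilon>0$ there is a neighbourhood $U$ of $\mathcal S$ with $|\{t\in[0,T]:u_ty\in U\}|\le\epsilon T$ for all $T$.
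\item[(d)] If $H_\Gamma$ is generated by unipotents and $V$ is a representation of it, every $\Gamma$-invariant probability measure on $P(V)$ is carried by $P(V^{H_\Gamma})$.
\end{enumerate}
\end{theorem}

Part (d) is a form of Borel's density theorem. The stabilizer of the measure is algebraic \cite[Theorem 3.2.4]{Z}, and the recurrent lines of a unipotent element are pointwise fixed.

\begin{lemma}\label{lem.unipotent}
In the setting of \textup{(c)}, suppose that the orbit of a point $y$ visits a compact set with positive upper density. Then it equidistributes towards an ergodic probability measure whose support contains $y$.
\end{lemma}

\begin{proof}
If $y\in\mathcal S$, apply (b) in a homogeneous subspace. Otherwise the orbit averages have a non-zero limit, which vanishes on $\mathcal S$ by (c). By (a), the whole space then has finite volume, and (b) applies again.
\end{proof}

\section{Recurrence and repulsion}\label{sec.recurrence}

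Let $\mathcal X$ be an invariant Borel subset of a locally compact $\Gamma_\mu$-space. A \emph{height} on $\mathcal X$ is a Borel function $\alpha:\mathcal X\to[0,\infty)$ whose sublevel sets are relatively compact in the ambient space and such that $P^N\alpha\le\alpha/2+b$ for some $N$ and $b$. Then $P^{jN}\alpha\le2^{-j}\alpha+2b$. By Fatou's lemma, every probability measure $\eta$ on $\mathcal X$ satisfies
\begin{equation}\label{eq.tight}
\limsup_n\ \mu^{*n}*\eta\,\{\alpha>R\}\le2b/R .
\end{equation}

\subsection{The cusps}

\begin{proposition}[Recurrence]\label{prop.height}
For small $\epsilon>0$ there are open sets $X_\epsilon$, invariant under $\Ad^{-1}(H)$ and increasing to $X$ as $\epsilon\to0$, each of which carries a continuous height.
\end{proposition}

\begin{proof}
We use the standard reduction (see \cite{EMa} and \cite[\S 6]{BQr}). There is a proper equivariant map from $X$ onto a product $\bar X=\prod S_i/\Lambda_i$. Here $S_i$ is the adjoint group of a semisimple quotient $\mathfrak s_i$ of $\g$ without compact factors, and $\Lambda_i$ is an irreducible non-uniform lattice. Heights on the factors can be added, so we treat a single factor. In higher rank, Margulis' arithmeticity theorem maps it properly to the space of unimodular lattices in $\mathfrak s_i\simeq\R^d$. We begin with this space.

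Call \emph{monomials} of a lattice $x$ the vectors $\pm v\in\bigwedge^r\R^d$ representing its primitive subgroups of rank $0<r<d$. Let $X_\epsilon$ be the set of $x$ all of whose $H$-fixed monomials have norm $>\epsilon$. These sets are open and invariant, and they exhaust the space. Put $\epsilon_r=\epsilon^{r(d-r)}$. Let $\psi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For a non-fixed $v\in\bigwedge^r\R^d$, define
\[
e^{\tau(v)}=\min_{i\le k}\Big(\frac{\epsilon_r}{d(v,F_{i+1})}\Big)^{1/\beta_i},\qquad\varphi(v)=\psi(\|v\|/\epsilon_r)\,e^{\delta\tau(v)},
\]
and put $\varphi=0$ on fixed vectors. Let $\alpha(x)$ be the maximum of $\varphi$ over the monomials of $x$. It is continuous on $X_\epsilon$, and its sublevel sets are relatively compact by Mahler's criterion.

Fix a small $\delta$, less than all the $\beta_i$. By Lemma \ref{lem.fkh}(2), there are $N$ and $A$, independent of $\epsilon$, such that
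\[
P^Ne^{\delta\tau}\le e^{\delta\tau}/4d,\qquad e^{\delta\tau(gv)}\le\tfrac A4e^{\delta\tau(v)}\quad(g\in\supp\mu^{*N}).
\]
For such $g$, the vector $gv-v$ depends only on the class of $v$ modulo fixed vectors. Hence, with $s=d(v,F_{k+1})/\epsilon_r$, the cutoff changes by $O(\min(1,s))$, while $e^{\delta\tau(gv)}=O(s^{-\delta/\beta_k})$. Therefore
\begin{equation}\label{eq.cutoff}
\varphi(gv)\le\psi(\|v\|/\epsilon_r)\,e^{\delta\tau(gv)}+C .
\end{equation}

We claim that, for small $\epsilon$ and $x\in X_\epsilon$ with $\alpha(x)>0$, at most one monomial of each rank satisfies $\varphi\ge\alpha(x)/A$. Suppose that $v,v'$ are two such monomials of rank $r$. Put $t=\min(\tau(v),\tau(v'))\ge0$, so that $\|v\|_t,\|v'\|_t\le\epsilon_r$. Let $v^-$ and $v^+$, of ranks $r-l$ and $r+l$ with $l\ge1$, represent the intersection and the saturated sum of the two subgroups. Comultiplication followed by multiplication in the exterior algebra is an equivariant map that sends $v\otimes v'$ to a non-zero integer multiple of $v^-\otimes v^+$. By Lemma \ref{lem.fkh}(3),
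\[
\|v^-\|_t\|v^+\|_t\le C^2\epsilon_r^2\le C^2\epsilon^2\epsilon_{r-l}\epsilon_{r+l}.
\]
So one of these vectors, say $v''$ of rank $r''$, has $\|v''\|_t\le C\epsilon\,\epsilon_{r''}$. If $C\epsilon<1/2$, then $r''\ne0,d$, the vector $v''$ is not fixed, and its cutoff equals $1$. Moreover $\tau(v'')\ge t+c\log(1/C\epsilon)$ for a constant $c>0$. For small $\epsilon$ this gives $\varphi(v'')>Ae^{\delta t}\ge\alpha(x)$, which is absurd.

By the claim and \eqref{eq.cutoff}, $P^N\alpha\le d\cdot\alpha/4d+\alpha/4+C$, as required.

In rank one, the cusps define a discrete $\Lambda_i$-invariant set of vectors in an exterior power of $\mathfrak s_i$. Its translates contain at most one short vector up to sign, and the norm of that vector tends to $0$ at infinity. The same function works with these vectors as monomials and $\epsilon_r=\epsilon$, and the claim is then immediate.
\end{proof}

\begin{remark}\label{rem.cusps}
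A unipotent automorphism $c$ of $\g$ acts on $\bar X$ as a unipotent element of $\prod S_i$. If $\Ad g\in Hc$, then $g\bar x$ and $c\bar x$ have the same $H$-fixed monomials. Thus $gx\in X_\epsilon$ whenever $c\bar x$ lies in a given compact set, with $\epsilon$ depending only on that set.
\end{remark}

\subsection{Fixed points}
Let $\Gamma_\mu$ act continuously on a Riemannian manifold $\mathcal V$ with a fixed point $y_0$. Let $\Phi$ be a continuous map from a neighbourhood of $y_0$ to a representation $V$ with $V^H=0$. Suppose that $\Phi(y_0)=0$ and that, as $y\to y_0$, locally uniformly in $g\in\Gamma_\mu$,
\begin{equation}\label{eq.Phi}
\Phi(gy)=g\Phi(y)+o(\|\Phi(y)\|),\qquad d(gy,y)=O(\|\Phi(y)\|).
\end{equation}

\begin{proposition}[Repulsion]\label{prop.repulsion}
Let $\mathcal V_1$ be a neighbourhood of $y_0$. There is a smaller neighbourhood $\mathcal V_0$ with the following property. Let $\mathcal X$ carry a height $\alpha$, and let $x\mapsto D(x)\subset\mathcal V$ be an equivariant Borel assignment such that $\#(D(x)\cap\mathcal V_1)$ is bounded on each sublevel set of $\alpha$. Then there are $C,s>0$ such that, for every probability measure $\eta$ on $\mathcal X$ and every $t>0$,
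\[
\limsup_n\ \mu^{*n}*\eta\,\{x:\ 0<\|\Phi(y)\|<t\text{ for some }y\in D(x)\cap\mathcal V_0\}\le Ct^s .
\]
\end{proposition}

\begin{proof}
Choose $\delta\le1$ and $N$ with $\int\|gv\|^{-\delta}d\mu^{*N}\le\|v\|^{-\delta}/4$ on $V$. Let $\psi$ be a Lipschitz cutoff with small support in $\mathcal V_1$, equal to $1$ on a neighbourhood $\mathcal V_0$. Put $\varphi=\psi\|\Phi\|^{-\delta}$. Set $\varphi=0$ off $\supp\psi$ and at the zeros of $\Phi$, which are fixed points. For $g\in\supp\mu\cup\supp\mu^{*N}$ and $y$ near $y_0$ with $\Phi(y)\neq0$, \eqref{eq.Phi} gives
\[
\varphi(gy)\le2\big(\psi(y)+C\|\Phi(y)\|\big)\|g\Phi(y)\|^{-\delta}.
\]
Hence, for some $A$, we have everywhere $1+\varphi(gy)\le A(1+\varphi(y))$ for $g\in\supp\mu$, and $P^N\varphi\le\varphi/2+A$. After passing to a multiple, the same $N$ serves for $\alpha$.

Let $\Xi(x)=1+\max_{D(x)}\varphi$ and $n=jN$. We have $\Xi(gx)\le A\Xi(x)$ for $g\in\supp\mu$. On $\{\alpha\le R\}$ we also have $P^n\Xi\le m_R2^{-j}\Xi+C_{n,R}$, where $m_R$ bounds the multiplicity. Put $f=\Xi^{1/n}$ and $a=2^{-1/(3N)}$. Then $P^nf\le Af$ everywhere. By Jensen's inequality, $P^nf\le a^2f+C'_{n,R}$ on $\{\alpha\le R\}$ when $j$ is large in terms of $R$.

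Choose $B\ge1$ with $1+2b/B\le1/a$, so that $P^n(\alpha+B)\le(\alpha+B)/a$. Next choose $R$, and then $j$, so large that also $P^n(\alpha+B)\le(\alpha+B)/4A$ on $\{\alpha>R\}$. By the Cauchy--Schwarz inequality, $\Psi=\sqrt{f(\alpha+B)}$ satisfies $P^n\Psi\le\sqrt a\,\Psi+C$ everywhere. The set in the statement is contained in $\{\Psi>t^{-\delta/(2n)}\}$, and we conclude as for \eqref{eq.tight}.
\end{proof}

\section{Perfect case: stationary measures}\label{sec.stationary}

Theorem \ref{thm.perfect}(1) will follow from the next proposition, applied in a suitable quotient.

\begin{proposition}[Additional invariance]\label{prop.drift}
Let $\Lambda'$ be a discrete subgroup of a second countable Lie group $G'$. Let $\Gamma_\mu\to G'$ be a continuous homomorphism whose adjoint action on $\g'$ comes from a representation of $H$. Let $Z$ be the connected subgroup with Lie algebra $\z=(\g')^H$. Let $\nu$ be an ergodic stationary probability measure on $X'=G'/\Lambda'$, carried by a set that has a height.

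If $\nu$ vanishes on every $Z$-orbit, then $\nu$ is invariant under a closed connected subgroup that is normalized by $\Gamma_\mu$ and not contained in $Z$.
\end{proposition}

In \S\S\ref{sec.lifts}--\ref{sec.drift} we keep these hypotheses and write $\g$ and $X$ for $\g'$ and $X'$.

\subsection{The lifted directions}\label{sec.lifts}
Let $\Omega=(\supp\mu)^\Z$ with the measure $\mu^{\otimes\Z}$. Write $\omega=(b,f)$, with past $b=(b_1,b_2,\dots)$ and future $f=(b_0,b_{-1},\dots)$. Let $(T\omega)_i=b_{i+1}$ and $g_n=b_1\cdots b_n$. Furstenberg's limit measures $\nu_b=\lim g_n\nu$ satisfy $\nu_b=g_n\nu_{T^nb}$. The measure $\hat\nu=\int\delta_\omega\otimes\nu_b\,d\omega$ is invariant and ergodic under $T(\omega,x)=(T\omega,b_1^{-1}x)$.

Let $\g=\bigoplus_\lambda\g_\lambda(\omega)$ be the Oseledets decomposition, so that $\g_\lambda(\omega)=g_n\g_\lambda(T^n\omega)$. Let $\Pi(\omega)=(\Pi_\lambda(\omega))_\lambda$ be its family of projections, with $\Pi_0=0$ if $0$ is not an exponent. The decomposition is a Lie algebra grading, and the projections preserve every invariant subspace. The spaces $\g_{\ge\lambda}$ depend only on $b$, and the spaces $\g_{\le\lambda}$ only on $f$.

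With the filtration of Lemma \ref{lem.fkh} for $V=\g$, put
\[
\e(b)=\bigoplus_{i\le k}F_i\cap\g_{\ge\beta_i}(b)=\bigoplus_{i\le k}F_i\cap\g_{\beta_i}(\omega).
\]
The $i$-th summand is the lift of the top Oseledets space of $F_i/F_{i+1}$. The space $\e(b)$ is a subalgebra. Indeed, if the bracket of the $i$-th and $j$-th summands is non-zero, then the invariant space $[F_i,F_j]$ has top exponent $\beta_i+\beta_j$. This number is therefore some $\beta_l$, and $[F_i,F_j]\subset F_l$. Since the $\beta_i$ are positive, $\e(b)$ consists of $\operatorname{ad}$-nilpotent elements.

For a second future $f'$, the map
\[
u(\omega,f')=\sum_\lambda\Pi_\lambda(b,f)\,\Pi_\lambda(b,f')
\]
is an automorphism of $\g$, because it compares two gradings that split the same filtration. Let $\kappa_\omega$ be its law for a random $f'$, and let $\cU(\omega)$ be the linear span of $\supp\kappa_\omega$.

Equivalently, $\cU(\omega)=\{\sum\Pi_\lambda(\omega)\ell_\lambda:\ell\in\mathcal L(b)\}$, where $\mathcal L(b)$ is the span of the essential range of $\Pi(b,\cdot)$. Almost surely $\Pi(\omega)\in\mathcal L(b)$. It follows that $\mathrm{id}\in\cU(\omega)$ and that $b_1^{-1}\mathcal L(b)b_1\subset\mathcal L(Tb)$. The two dimensions have the same law, so this inclusion is an equality. Hence $\cU(\omega)=b_1\cU(T\omega)b_1^{-1}$.

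Define norms on $\g$, depending on $\omega$, by
\[
\rho_n(v)=\max\{\|g_nug_n^{-1}v\|:\ u\in\cU(T^n\omega),\ \|u\|\le1\}.
\]
Then $\rho_n\ge\rho_0=\|\cdot\|$, and the ratios $(\rho_{n+1}/\rho_n)^{\pm1}$ are uniformly bounded. Let $c_n\ge1$ be the least constant such that $\rho_n([v,v'])\le c_n\rho_n(v)\rho_n(v')$. Expanding $u$ in a basis made of automorphisms gives $c_n\le c(T^n\omega)$ for a finite measurable function $c$. The norms $q_n=c_n\rho_n$ satisfy, for some constant $A>1$,
\begin{equation}\label{eq.norms}
q_n([v,v'])\le q_n(v)q_n(v'),\qquad A^{-1}q_n\le q_{n+1}\le Aq_n .
\end{equation}

Let $100\chi$ be the smallest gap in the set formed by $0$ and the Lyapunov exponents. Say that $n$ is \emph{regular} for $\omega$ if:
\begin{itemize}
\item $g_n$ stretches each vector of $\g_\lambda(T^n\omega)$ by a factor in $[e^{n(\lambda-\chi)},e^{n(\lambda+\chi)}]$;
\item the projections $\Pi_\lambda(\omega)$ and $\Pi_\lambda(T^n\omega)$ have norm at most $e^{\chi n}$;
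\item for every $w\in F_i\ominus F_{i+1}$ there is $u$ in the unit ball of $\cU(T^n\omega)$ with $\|\Pi_{\beta_i}(T^n\omega)uw\|\ge e^{-\chi n}\|w\|$.
\end{itemize}
The probability that $n$ is regular tends to $1$. For the last condition, note that $\Pi_{\beta_i}(\omega)u(\omega,f')w=\Pi_{\beta_i}(b,f')w$. If $w\ne0$, this is non-zero for almost every $f'$, by Lemma \ref{lem.fkh}(1). So the maximum over $u$ is a norm on $F_i\ominus F_{i+1}$ whose law does not depend on $n$.

\begin{lemma}[The fibres are forgotten]\label{lem.expansion}
Let $n$ be large and regular for $\omega$ and $\omega'$, where $T^nb=T^nb'$. Put $g'_n=b_1'\cdots b_n'$ and $u=\sum_\lambda\Pi_\lambda(T^n\omega)\Pi_\lambda(T^n\omega')$. For $v\in\g$, let $w=g_n^{-1}v$ and let $w_0$ be the orthogonal projection of $w$ to $\z$. Then there is $e\in\e(T^nb)$ such that, up to errors of norm at most $e^{-\chi n}\rho_n(v)$,
\[
w\approx w_0,\qquad w_0\approx\Pi_0(\omega)v,\qquad g_n'w\approx g_n'e+w_0,\qquad g_nuw\approx g_ne+w_0 .
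\]
\end{lemma}

\begin{proof}
Write $w=w_0+\sum_{i=1}^kw_i$ with $w_i\in F_i\ominus F_{i+1}$. Let $i$ achieve the maximum $S$ of the numbers $e^{n\beta_i}\|w_i\|$. For $u'\in\cU(T^n\omega)$, the map $\Pi_{\beta_i}(T^n\omega)u'$ kills $F_{i+1}$. For $j<i$ we have $\|w_j\|\le e^{-100\chi n}\|w_i\|$. Applying $\Pi_{\beta_i}(\omega)$ to $g_nu'w$ and using regularity, we get
\[
e^{\chi n}\rho_n(v)\ge e^{n(\beta_i-\chi)}\big(e^{-\chi n}-ke^{-99\chi n}\big)\|w_i\| .
\]
Thus $S\le2e^{3\chi n}\rho_n(v)$, which gives $w\approx w_0$.

Put $e=\sum_{i=1}^k\Pi_{\beta_i}(T^n\omega')w_i$. The remaining Oseledets components of $w_i$ have exponents at most $\beta_i-100\chi$. They contribute $O(e^{-97\chi n}S)$ to $g_n'w$ and to $g_nuw$. Since $u$ fixes $e$ and $w_0$, the last two estimates follow. For the second estimate, take $\omega'=\omega$ in this computation and apply $\Pi_0(\omega)$.
\end{proof}

\subsection{Finding close pairs}
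By the Campbell--Hausdorff formula there is $r_0\in(0,1)$ such that every norm $q$ with $q([v,v'])\le q(v)q(v')$ satisfies
\begin{equation}\label{eq.bch}
q\big(\log(\exp v\,\exp(-v'))\big)\le2q(v-v')\qquad\text{if }q(v),q(v')\le Ar_0 .
\end{equation}

\begin{lemma}\label{lem.pairs}
There is $\theta>0$ with the following property. Let $\epsilon>0$ be small and let $N$ be large in terms of $\epsilon$. Let $K_1,\dots,K_N\subset\Omega\times X$ have average $\hat\nu$-measure at least $1-\theta$. Then some $K_n$ contains two points $(\omega,x)$ and $(\omega,\exp(v)x)$ with
\[
\|v\|\le\epsilon,\qquad r_0/A\le q_n(v)\le r_0 .
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop.repulsion} on $X\times X$ with the sum of the two heights. Take $\mathcal V=\g$, let $\Phi$ be the projection to $\g/\z$, and put $D(x,x')=\{w:\exp(w)x=x'\}$. For a small $r>0$, consider the open sets
\[
U_t=\{(x,\exp(w)x):\ \|w\|<r,\ d(w,\z)<t\}.
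\]
The measures $\mu^{*n}*(\nu\otimes\nu)$ give no mass to pairs in a common $Z$-orbit, and they converge to $\nu^{(2)}=\int\nu_b\otimes\nu_b\,db$. Hence
\begin{equation}\label{eq.dimension}
\nu^{(2)}(U_t)\le Ct^s .
\end{equation}

Suppose that there is no pair as in the statement. Partition a compact set of $\nu$-measure $>0.9$ into $m_\epsilon$ pieces, each lying in a small chart. Two points of a piece then differ by $\exp(v)$ for a unique small $v$, and we can arrange that $\|v\|\le\epsilon$ and $q_0(v)\le r_0$.

Let $J(\omega,x)=\{n\le N:(\omega,x)\notin K_n\}$. Let $E$ be the set of $(\omega,x)$ such that $x$ lies in the compact set, $|J|\le4\theta N$, $N$ is regular for $\omega$, and $\epsilon\|\Pi_0(\omega)\|<r/2$. We have $\hat\nu(E)\ge1/2$.

Fix $\omega$ and divide the slice $E_\omega$ according to the piece and to the value of $J$. We refine these cells successively, so that after step $n$ two points of a cell differ by $\exp(v)$ with $q_n(v)\le r_0$.
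\begin{itemize}
\item If $n\ge1$ and $n\notin J$, our assumption improves this bound to $r_0/A$. By \eqref{eq.norms}, step $n+1$ requires no refinement.
\item Otherwise, the logarithms taken from one point of the cell lie in a $q_{n+1}$-ball of radius $Ar_0$. Cover this ball by $(1+8A)^{\dim\g}$ sets of diameter $r_0/2$ and use \eqref{eq.bch}.
\end{itemize}
We end with at most $m_\epsilon e^{\theta'N}$ cells, where $\theta'$ does not depend on $\epsilon$ and tends to $0$ with $\theta$.

By Lemma \ref{lem.expansion}, $g_N^{-1}$ sends each pair from a final cell into $U_t$, where $t=e^{-\chi N}$. The Cauchy--Schwarz inequality gives $\nu^{(2)}(U_t)\ge e^{-\theta'N}/4m_\epsilon$. If $\theta'<s\chi$, this contradicts \eqref{eq.dimension} for large $N$.
\end{proof}

\subsection{Resampling the past}

\begin{lemma}\label{lem.coupling}
For $n\le N$ there is a coupling $(\omega,\omega')$ of $\mu^{\otimes\Z}$ with itself, in which only the letters $b_1,\dots,b_n$ change, with the following property. Take $n$ uniform in $\{1,\dots,N\}$ and let $N\to\infty$. With probability tending to $1$ in $(n,\omega)$:
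\begin{enumerate}
\item $h=g_n'g_n^{-1}$ is almost surely a $2$-bi-Lipschitz map from $\e(b)$ to $\e(b')$;
\item the conditional law, given $\omega$, of the map $u$ of Lemma \ref{lem.expansion} is carried by $\cU(T^n\omega)$ and is at L\'evy--Prokhorov distance $o(1)$ from $\kappa_{T^n\omega}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\e(T^Nb)$, compare the norm $\|g_Ne\|$ with the reference norm $(\sum e^{2N\beta_i}\|e_i\|^2)^{1/2}$, where the $e_i$ are the components of $e$. By Oseledets' theorem, they agree up to a factor $e^{o(N)}$ outside an event of probability $o(1)$. Write the first norm in an orthonormal basis of the second, chosen as a function of $T^Nb$. Rounding its Gram matrix sorts the possibilities into $e^{o(N)}$ classes, in each of which the norms agree up to a factor $2$. Let $\Theta(b)$ be this class, with one additional value on the exceptional event. The entropy of $\Theta$ is $o(N)$.

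Sample $b'_1,\dots,b'_n$ from the conditional law of $b_1,\dots,b_n$ given $(\Theta,T^nb)$. Then $\omega'$ has the required law and $\Theta(b')=\Theta(b)$. Since $h=g'_Ng_N^{-1}$, we obtain (1).

The conditional entropies $I_n$ of $\Theta$ given $T^nb$ increase with $n$ and are $o(N)$. The difference $I_n-I_{n-\ell}$ is the mutual information of $\Theta$ and $(b_n,\dots,b_{n-\ell+1})$ given $T^nb$. Its sum over $n$ is at most $\ell I_N$. Let $\ell\to\infty$ so slowly that $\ell(1+I_N)=o(N)$. By Pinsker's inequality, the law of $(b'_n,\dots,b'_{n-\ell+1})$ given $\omega$ is close to $\mu^{\otimes\ell}$ in total variation, with probability tending to $1$.

These are the first $\ell$ letters of the future of $T^n\omega'$. Since $\Pi$ is a limit in probability of functions of the past and of the first $\ell$ future letters, the estimate in (2) follows. Finally, $\Pi(T^n\omega')\in\mathcal L(T^nb)$ almost surely, so $u\in\cU(T^n\omega)$.
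\end{proof}

\subsection{The drift}\label{sec.drift}

\begin{proof}[Proof of Proposition \ref{prop.drift}]
Regard $\e(b)$ as a simply connected nilpotent group acting on $X$ through $\exp$. Almost every stabilizer is trivial, because $g_n^{-1}$ contracts $\e(b)$ while $g_n^{-1}x$ is recurrent. Let $\sigma_{b,x}$ be the leafwise measures of $\nu_b$ for this action \cite[\S 6]{EiL}. They are Radon measures on $\e(b)\subset\g$, defined up to a scalar, whose supports contain $0$. We normalize them by a fixed bump function at $0$. For points in a $T$-invariant conull set,
\begin{equation}\label{eq.leafwise}
\sigma_{b,x}\propto(g_n)_*\sigma_{T^n(b,x)},\qquad\sigma_{b,x}\propto\sigma_{b,\exp(e)x}\cdot e,
\end{equation}
where the dot denotes right translation. Let $R(b,x)$ be the closed group of those $e$ for which $\sigma_{b,x}\cdot e\propto\sigma_{b,x}$.

\smallskip
\emph{Step 1: $R(b,x)$ is almost surely non-trivial.} Suppose not. By ergodicity it is then almost surely trivial.

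The support of $\kappa_\omega$ spans $\cU(\omega)$. By compactness, if $a>0$ is small in terms of $\omega$, every seminorm $\rho$ on $\cU(\omega)$ with maximum $1$ on the unit ball satisfies
\begin{equation}\label{eq.spread}
\kappa_\omega\{u:\ \rho(u)>2a,\ \|u\|<1/(2a)\}>2a .
\end{equation}
Let $\Omega_a$ be the set where \eqref{eq.spread} holds and $c(\omega),\|\Pi_0(\omega)\|\le1/a$. Fix $a<1/2$ such that $\Omega_a$ has measure $>1-\theta/10$. By Lusin's theorem, there is a compact set $K\subset\Omega\times X$ of measure $>1-a\theta/100$ on which $\e$ and $\sigma$ are continuous, \eqref{eq.leafwise} holds, and $R$ is trivial.

For $n\le N$, use the coupling of Lemma \ref{lem.coupling}, sampling $\omega'$ independently of $x$ given $\omega$. Since $h\nu_b=\nu_{b'}$, the point $(\omega',hx)$ has law $\hat\nu$. Let $K_n$ be the set of $(\omega,x)\in K$ such that:
\begin{itemize}
\item $\omega$ and $T^n\omega$ lie in $\Omega_a$, and $n$ is regular for $\omega$;
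\item both conclusions of Lemma \ref{lem.coupling} hold, with distance less than $a$;
\item with conditional probability $>1-a/3$, we have $(\omega',hx)\in K$ and $n$ is regular for $\omega'$.
\end{itemize}
By Markov's inequality, the sets $K_n$ have average measure $>1-\theta$ for large $N$. Given $\epsilon$, Lemma \ref{lem.pairs} provides $n,\omega,x$ and $v$. We have $ar_0/A\le\rho_n(v)\le r_0$, and $n\to\infty$ as $\epsilon\to0$ by \eqref{eq.norms}.

Apply \eqref{eq.spread} at $T^n\omega$ to the seminorm $u\mapsto\|g_nug_n^{-1}v\|/\rho_n(v)$. With conditional probability $>a$,
\[
a\rho_n(v)\le\|g_nug_n^{-1}v\|\le\rho_n(v)/a .
\]
We can therefore choose $\omega'$ such that this holds, $n$ is regular for $\omega'$, and both $(\omega',hx)$ and $(\omega',\exp(hv)hx)$ lie in $K$.

Let $\epsilon\to0$. In Lemma \ref{lem.expansion} we have $w_0\to0$. Hence $\|g_ne\|$ stays between two positive constants, and $hv=h(g_ne)+o(1)$. Along a subsequence, $hv$ tends to a non-zero vector $e'$, the maps $h|_{\e(b)}$ tend to an isomorphism $h_\infty$, and the four points converge in $K$. The first two points have a common limit $z$. The last two tend to points $(\omega',x')$ and $(\omega',\exp(e')x')$, with $e'\in\e(b')$.

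By continuity and the first identity in \eqref{eq.leafwise}, the leafwise measures at these last two points are both proportional to $(h_\infty)_*\sigma_z$. By the second identity, $e'\in R(b',x')$. This contradicts the choice of $K$.

\smallskip
\emph{Step 2: conclusion.} This step follows \cite{BQ1,BQ2}. We have $R(T^n(b,x))=g_n^{-1}R(b,x)$, and $g_n^{-1}$ contracts $\e(b)$. By Poincar\'e recurrence, $R(b,x)$ is not discrete, so its identity component $R^\circ(b,x)$ is non-trivial. The factor of proportionality defines a character of $R^\circ(b,x)$. This character is trivial, since otherwise its differential would tend to infinity along the $T$-orbit.

By \eqref{eq.leafwise}, $R^\circ(b,\exp(e)x)$ is the conjugate of $R^\circ(b,x)$ by $e$. So the orbits of these groups in the leaf of $x$ are the cosets $eR^\circ(b,x)$, along which $\sigma_{b,x}$ disintegrates into Haar measures. Hence the conditional measures of $\nu_b$ for the map $x\mapsto R^\circ(b,x)$ are invariant under the corresponding unipotent groups (cf.\ \cite[Proposition 4.3]{BQ1}). By Theorem \ref{thm.known}(a), their ergodic components are homogeneous.

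Let $Y(b,x)$ be the support of the component through $x$. Then $Y(b,x)=b_1Y(T(b,x))$, and $b_1$ is independent of $T(b,x)=(Tb,b_1^{-1}x)$. So the law of $\pm p_{Y(b,x)}$ is stationary. By Lemma \ref{lem.fkh}(1) this vector is fixed by $H$, and by ergodicity it is constant up to sign. Thus $M^\circ_{Y(b,x)}$ is a constant group normalized by $\Gamma_\mu$, and it preserves $\nu$. Its Lie algebra meets $\e(b)$ non-trivially, so it is not contained in $\z$.
\end{proof}

\subsection{Homogeneity}
We return to $X=G/\Lambda$.

\begin{proof}[Proof of Theorem \ref{thm.perfect}(1)]
Let $\nu$ be ergodic and stationary. Let $W$ be the largest subgroup that is generated by $\Ad$-unipotent one-parameter subgroups, is normalized by $\Gamma_\mu$, and preserves $\nu$. The $W$-ergodic components of $\nu$ are the measures $\nu_{\ol{Wy}}$. The map $y\mapsto\pm p_{\ol{Wy}}$ is equivariant. By Lemma \ref{lem.fkh}(1) and ergodicity, it almost surely equals $\pm p$ for one $H$-fixed vector $p$.

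Thus $\ol{Wy}=Ly$ almost surely, for a closed connected group $L\supset W$ that preserves $\nu$. By Theorem \ref{thm.known}(b), $\nu$ is carried by countably many closed $N_p$-orbits, and hence by a single one, $N_px$.

Put $G'=N_p/L$. The space $X'=L\backslash N_px$ is the quotient of $G'$ by a discrete subgroup. Let $\nu'$ be the image of $\nu$ in $X'$. An element of $N_p$ preserves $\nu$ if and only if it preserves $\nu'$. By ergodicity, $\nu$ is carried by some $X_\epsilon$. Taking the infimum of its height along the fibres gives a height on the image of $X_\epsilon\cap N_px$.

Suppose that $\nu'$ vanishes on every $Z$-orbit. Proposition \ref{prop.drift} gives a connected group $L_1\supset L$, normalized by $\Gamma_\mu$ and preserving $\nu$, such that $H$ acts non-trivially on $\mathfrak l_1/\mathfrak l$. Some $\R$-diagonalizable element of $H$ then has an eigenvector $w\in\mathfrak l_1\setminus\mathfrak l$ whose eigenvalue has modulus different from $1$. This forces $\operatorname{ad}w$ to be nilpotent. So the $\Ad$-unipotent one-parameter subgroups of $L_1$ generate a group larger than $W$, a contradiction.

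Hence some $Z$-orbit has positive mass. The $Z$-orbits of maximal mass are finite in number and are permuted by $\Gamma_\mu$. By ergodicity they carry $\nu'$ and are permuted transitively. Give their union its intrinsic Riemannian metric, for which $\Gamma_\mu$ acts by isometries commuting with $Z$. The function
\[
\phi(y)=\int\max(0,1-d(y,z))\,d\nu'(z)
\]
vanishes at infinity and satisfies $\phi(y)=\int\phi(g^{-1}y)\,d\mu(g)$. The set where it is maximal is therefore compact and invariant. So the closure $K$ of the image of $\Gamma_\mu$ in the isometry group is a compact Lie group. By ergodicity and the maximum principle on $K$, $\nu'$ is the invariant measure on an orbit $Ky$.

The group $\{z\in Z:zy\in K^\circ y\}$ commutes with $K$, preserves $\nu'$ and is transitive on $K^\circ y$. Together with $\Gamma_\mu$, it is transitive on $Ky$. Hence $\nu$ is invariant and homogeneous.
\end{proof}

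\section{Perfect case: isolation and equidistribution}\label{sec.isolation}

In this section, $\Gamma$ is any subgroup of $G$ with $H_\Gamma=H$ whose closure contains $\Gamma_\mu$. It has a finitely generated subgroup with the same Zariski closure. Indeed, modulo the largest identity component $H_\Delta^\circ$ with $\Delta<\Gamma$ finitely generated, $\Ad\Gamma$ is a torsion group. It is then virtually abelian by the Jordan--Schur theorem, and $H$ is perfect.

\subsection{Families of invariant subspaces}
The invariant translates of $Y$ are the fixed points of $\Gamma$ in $G/M_Y$. This set may be singular, so we measure the distance to it by its defining equations.

\begin{lemma}\label{lem.local}
Let $M<G$ be closed, let $\Delta<M$ satisfy $H_\Delta=H$, and let $y_0$ be the base point of $G/M$. There is an analytic map $\Phi$, from a neighbourhood of $y_0$ to a representation $V$ with $V^H=0$, that satisfies \eqref{eq.Phi} locally uniformly in $g\in M\cap\Ad^{-1}(H)$. Near $y_0$, the zeros of $\Phi$ are exactly the $\Delta$-fixed points, and they have the form $gy_0$ with
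\begin{equation}\label{eq.commute}
\gamma g\gamma^{-1}\in gM^\circ\quad\text{for all }\gamma\in\Ad^{-1}(H).
\end{equation}
\end{lemma}

\begin{proof}
The group $H$ acts by automorphisms on the universal cover $\tilde G$ and preserves the connected subgroup $\tilde M$ with Lie algebra $\operatorname{Lie}(M)$. So it acts on the cover $\tilde G/\tilde M$ of $G/M$. For $\gamma\in M\cap\Ad^{-1}(H)$, the action of $\Ad\gamma$ covers that of $\gamma$. We identify the two spaces near their base points.

Let $\mathcal O$ be the Noetherian local ring of analytic germs at $y_0$, with maximal ideal $\n$. The map $w\mapsto\exp(w)y_0$ shows that $H$ acts algebraically on each $\mathcal O/\n^j$. Let $I$ be the ideal generated by the germs $f\circ\gamma-f$, with $f\in\mathcal O$ and $\gamma\in\Delta$. Krull's theorem gives $I=\bigcap_j(I+\n^j)$. By Zariski density, $I$ therefore contains $f\circ h-f$ for all $h\in H$, and $\zeta f$ for all $\zeta\in\operatorname{Lie}(H)$.

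By the Artin--Rees lemma, $I/\n I$ is a subquotient of some $\mathcal O/\n^j$. Thus $V=(I/\n I)^*$ is an algebraic representation. If $\ell\in V^H$, each map $h\mapsto\ell(f\circ h-f)$ is a continuous homomorphism $H\to\R$, which vanishes since $H$ is perfect. Hence $\ell=0$.

Let the coordinates of $\Phi$ lift a basis of $I/\n I$. They generate $I$ by Nakayama's lemma. So $\Phi(hy)=B(h,y)\Phi(y)$ for an analytic matrix $B(h,\cdot)$ whose value at $y_0$ is the action of $h$ on $V$. Moreover, the coordinates of $hy-y$ in a chart lie in $I$. This gives \eqref{eq.Phi}. Local uniformity follows by integrating the corresponding relations for the vector fields $\zeta$.

A $\Delta$-fixed point near $y_0$ annihilates a finite set of generators of $I$, so it is a zero of $\Phi$. Conversely, at a zero of $\Phi$ near $y_0$ the fields $\zeta$ vanish, and representatives of the finitely many components of $H$ fix the point. It is thus $H$-fixed in $\tilde G/\tilde M$, which gives \eqref{eq.commute}.
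\end{proof}

Let $C$ be a connected component of a $\Gamma$-invariant homogeneous subspace $Y$. If $g$ satisfies \eqref{eq.commute} for $M^\circ=M_Y^\circ$ and $\gamma\in\Gamma$, then
\begin{equation}\label{eq.components}
\gamma gC=g\gamma C\qquad(\gamma\in\Gamma).
\end{equation}
In particular, $\Gamma$ permutes transitively the components of every invariant translate that is close to a $\Gamma$-ergodic subspace.

\begin{lemma}[Countability]\label{lem.countable}
The $\Gamma$-ergodic homogeneous subspaces, and also their connected components, lie in countably many $G$-orbits.
\end{lemma}

\begin{proof}
Translating $Y$ and conjugating $\Gamma$, write $Y=M\Lambda/\Lambda$ with $M=M_Y$. Let $J$ be the Zariski closure of $\Ad(M\cap\Lambda)$. It is defined over the countable field generated by the entries of $\Ad\Lambda$, so it has countably many possible values. By Chevalley's theorem, $J$ is the stabilizer of a line $\ell$ in a representation of $\operatorname{GL}(\g)$. By Theorem \ref{thm.known}(d) and ergodicity, the map $m\Lambda\mapsto m\ell$ is constant on $Y$. Hence $\Ad M\subset J$, and $M^\circ$ is a normal subgroup of $G_J=\Ad^{-1}(J)$.

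The group $M^\circ\cap\Lambda$ is a lattice in a connected Lie group. It is thus finitely generated, and it too has countably many possible values. Let $G_1$ be the smallest closed normal subgroup of $G_J$ that contains it. Then $M^\circ/G_1$ has finite Haar measure, so it is a compact connected normal subgroup of $G_J/G_1$. A Lie group has only countably many such subgroups, since they are normal in the largest one. This proves the statement for components.

Fix a finitely generated $\Gamma_0<\Gamma$ with $H_{\Gamma_0}=H$. Each component is fixed by one of the countably many finite-index subgroups $\Delta<\Gamma_0$. By Lemma \ref{lem.local} and \eqref{eq.components}, a $\Delta$-fixed component near a given $\Delta$-fixed component $C$ has the form $gC$ with $\Gamma gC=g\Gamma C$. The Lindel\"of property concludes the proof.
\end{proof}

Let $\cY$ be the set of $\Gamma$-fixed points in the disjoint union of the countably many spaces $G/M_Y$ with $Y$ $\Gamma$-ergodic. For $O\subset\cY$, let $[O]\subset X$ be the union of the members of $O$.

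\begin{proposition}[Isolation]\label{prop.isolation}
Let $O$ be a sufficiently small open neighbourhood in $\cY$ of a $\Gamma$-ergodic $Y_0$. Let $\eta_j\to\nu$ be probability measures on $X$. Suppose that the $\eta_j$ are $\mu$-stationary, or that they form a subsequence of $\frac1N\sum_{n<N}\mu^{*n}*\delta_x$. Then, for every open set $U\subset X$,
\[
\liminf_j\eta_j([O]\cap U)\ge\nu([O]\cap U).
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop.repulsion} on $X_\epsilon$, with $\mathcal V=G/M_{Y_0}$, the map $\Phi$ of Lemma \ref{lem.local}, and $D(x)=\{Y\in\mathcal V:x\in Y\}$. The incidence space $\{(Y,x):x\in Y\}$ is closed in $\mathcal V\times X$ and is a covering space of $X$. This gives the required bound on multiplicities over compact sets.

Write $O=\tilde O\cap\{\Phi=0\}$ with $\tilde O\subset\mathcal V_0$ open. The union $U_t$ of the $Y\in\tilde O$ with $\|\Phi(Y)\|<t$ is open and contains $[O]$. We have
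\[
\limsup_j\eta_j(U_t\setminus[O])\le Ct^s+\nu(X\setminus X_\epsilon),
\]
where $C$ and $s$ depend on $\epsilon$. On the other hand, $\liminf_j\eta_j(U_t\cap U)\ge\nu([O]\cap U)$. Let $t\to0$ and then $\epsilon\to0$.
\end{proof}

\subsection{Equidistribution}

\begin{proof}[Proof of Theorem \ref{thm.perfect}(2)]
Take $\Gamma=\Gamma_\mu$. The averages are tight by Proposition \ref{prop.height} and \eqref{eq.tight}. A limit $\nu$ is stationary. By part (1), $\nu=\int\nu_Y\,d\xi(Y)$ for a probability measure $\xi$ on the ergodic members of $\cY$.

Let $Y_0\in\supp\xi$ be ergodic. For each small neighbourhood $O$ of $Y_0$ we have $\nu([O])>0$. By Proposition \ref{prop.isolation}, the orbit of $x$ meets the invariant set $[O]$, so $x\in[O]$. Shrinking $O$ gives $x\in Y_0$. Thus $\ol{\Gamma x}\subset Y_0\subset\supp\nu\subset\ol{\Gamma x}$. It follows that $Y_0=\ol{\Gamma x}$ and that $\nu=\nu_{Y_0}$.
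\end{proof}

\section{General case}\label{sec.general}

Let now $H=H_\Gamma$ be generated by unipotents. Passing to a dense subgroup, we may assume that $\Gamma$ is countable. Let $H_*$ be the last term of the derived series of the algebraic group $H$. It is perfect and generated by unipotents. The quotient $Q=H/H_*$ is unipotent, and the unipotent radical of $H$ surjects onto it.

The normal subgroup $\Gamma_*=\Gamma\cap\Ad^{-1}(H_*)$ contains a term of the derived series of $\Gamma$, so $H_{\Gamma_*}=H_*$. Write $\Gamma_*$ as an increasing union of finitely generated groups $\Delta_j$ with $H_{\Delta_j}=H_*$. Let $\mu$ be the uniform measure on a finite generating set of $\Delta_1$. From now on, $X_\epsilon$ and $\cY$ refer to $\mu$ and $\Gamma_*$.

In a space \eqref{eq.quotient} for which $H_*$ fixes $p$, we denote by $Z$ the connected subgroup of $G'$ with Lie algebra $\z=(\g')^{H_*}$. The group $\Gamma\cap N_p$ normalizes $Z$ and acts unipotently on $\z$, through its image in $Q$.

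\subsection{Invariant measures}

\begin{proof}[Proof of Theorem \ref{thm.invariant}]
Let $\nu$ be $\Gamma$-invariant and ergodic. By Theorem \ref{thm.perfect}, the sets $\ol{\Delta_jy}$ form an increasing sequence of homogeneous subspaces. Their connected component through $y$ is eventually constant, and we call it $C(y)$. It does not depend on the exhaustion $(\Delta_j)$, so $C(\gamma y)=\gamma C(y)$ for all $\gamma\in\Gamma$.

By Theorem \ref{thm.known}(d) and ergodicity, $p_{C(y)}=\pm p$ almost surely, for one $H$-fixed vector $p$. Thus $C(y)=Ly$ for a constant group $L$. The sets $\{y:\dim\ol{\Delta_jy}=\dim L\}$ increase to a conull set, and on the $j$-th set the $\Delta_j$-ergodic components of $\nu$ are $L$-invariant. Hence $\nu$ is $L$-invariant, and $\nu=\int\nu_C\,d\nu'(C)$, where $\nu'$ is the law of $C(y)$.

By Lemma \ref{lem.countable} and ergodicity, $\nu'$ lives on a single space \eqref{eq.quotient}. Each $C(y)$ is fixed by one of the countably many finite-index subgroups of $\Delta_1$. By \S\ref{sec.subspaces}, $\nu'$ is therefore carried by countably many $Z$-orbits, and hence by one orbit of the Lie group $Z\rtimes\Gamma$. In that group, $\Gamma$ consists of $\Ad$-unipotent elements.

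By Theorem \ref{thm.known}(a), $\nu'$ is carried by an orbit of its stabilizer. The same is then true of $\nu$, and such an orbit is closed \cite[Theorem 1.13]{Rag}.
\end{proof}

We can now treat the group $\Gamma_*$, which need not be finitely generated.

\begin{lemma}\label{lem.core}\leavevmode
\begin{enumerate}
\item Every $\ol{\Gamma_*x}$ is a $\Gamma_*$-ergodic homogeneous subspace.
\item A sequence of $\Gamma_*$-ergodic homogeneous subspaces $Y_j$ of bounded volume, all meeting one $X_\epsilon$, has a subsequence that converges in $\cY$ to a $\Gamma_*$-ergodic subspace.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), put $Y_j=\ol{\Delta_jx}$ and choose $X_\epsilon\ni x$. In both cases $\nu_{Y_j}(X_\epsilon)=1$ by ergodicity, so the $\nu_{Y_j}$ are tight by \eqref{eq.tight}. Pass to a subsequence converging to $\nu$. This measure is $\Gamma_*$-invariant, so Theorem \ref{thm.invariant} gives an ergodic decomposition $\nu=\int\nu_Y\,d\xi(Y)$. Let $Y_0\in\supp\xi$ be ergodic and let $O$ be a small neighbourhood of it. By Proposition \ref{prop.isolation}, $\nu_{Y_j}([O])>0$ for large $j$. Almost every point of $Y_j$ has a dense orbit in it, so $Y_j$ lies in a member of $O$.

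In case (1), we get $x\in Y_0\subset\ol{\Gamma_*x}$ by shrinking $O$. In case (2), we may assume that $\dim Y_j$ is constant. Lemma \ref{lem.plaques}, applied at a point with dense orbit in $Y_0$, gives $\dim Y_0\le\dim Y_j$. By \eqref{eq.components}, $Y_j$ equals the member of $O$ that contains it. Hence $Y_j\to Y_0$.
\end{proof}

\subsection{Adding one element}\label{sec.cyclic}
We first prove a particular case of Theorem \ref{thm.closure}, from which the general case will be deduced.

\begin{proposition}\label{prop.cyclic}
Let $\gamma\in\Gamma$, $\Gamma'=\langle\Gamma_*,\gamma\rangle$, $x\in X$ and $Y=\ol{\Gamma_*x}$. Then $\ol{\Gamma'x}$ is a $\Gamma'$-ergodic homogeneous subspace, and $\frac1N\sum_{n<N}\gamma^n\nu_Y\to\nu_{\ol{\Gamma'x}}$.
\end{proposition}

\begin{proof}
Write $\Ad\gamma\in H_*c$ with $c\in H$ unipotent. By Remark \ref{rem.cusps} and Theorem \ref{thm.known}(b) on $\bar X$, the upper density of $\{n:\gamma^nx\notin X_\epsilon\}$ tends to $0$ with $\epsilon$. By \eqref{eq.tight}, the averages are tight. Let $\nu$ be a limit, and let $\nu=\int\nu_{Y'}\,d\xi(Y')$ be its $\Gamma_*$-ergodic decomposition.

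Let $k$ be the least dimension that occurs with positive $\xi$-measure. Choose an ergodic $Y_0\in\supp\xi$ of dimension $k$ and a small relatively compact neighbourhood $O$ of it. Let $R_0$ bound the volumes of the members of $O$. Choose a compact set $K\subset[O]$ with $\nu(K)>0$ such that $\dim\ol{\Gamma_*y}\ge k$ for all $y\in K$.

\smallskip
\emph{Step 1: linearization.} Let $R>R_0$ be large. By Lemma \ref{lem.plaques}, $K$ has an open neighbourhood $U$ with the following property. If two $\Gamma_*$-invariant homogeneous subspaces of dimension $k$ and volume at most $R$ pass through a common point of $U$, then they have the same Lie algebra, and so they share a component.

Call $n\ge0$ \emph{good} if $\gamma^nY$ meets $U$ and lies in a member of $O$. Write this member as $\gamma^nY_n$, so that $Y\subset Y_n$. By Proposition \ref{prop.isolation} and the ergodicity of $\gamma^nY$, the good integers have upper density at least $\nu(K)$.

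The vector $p_{Y_n}$ is fixed by $H_*$. So $f_n(t)=\|c^tp_{Y_n}\|^2$ is a polynomial of bounded degree, equal to $\operatorname{vol}(\gamma^tY_n)^2$ at integers $t$. By the choice of $U$ and \eqref{eq.components},
\begin{equation}\label{eq.unique}
n,m\text{ good and }f_n(m)\le R^2\ \Longrightarrow\ Y_n=Y_m\text{ and }f_n(m)\le R_0^2 .
\end{equation}

We claim that some $f_n$ is constant. Suppose not. Let $I_n$ be the largest interval centred at a good $n$ on which $f_n\le R^2$. By \eqref{eq.unique}, $f_n=O(R_0^2)$ within distance $1$ of each good integer of $I_n$. By Remez' inequality, $I_n$ contains at most $C(R_0/R)^s|I_n|$ good integers, where $C,s>0$ do not depend on $R$.

If $I_n$ contains the first good integer $n_0$, then $f_{n_0}(n)\le R_0^2$ by \eqref{eq.unique}. This happens for only finitely many $n$. For the other good $n$ we have $I_n\subset[0,2n]$. Extracting covers of multiplicity at most two, we find that the good integers have upper density at most $4C(R_0/R)^s$. For large $R$ this is less than $\nu(K)$, and the claim follows.

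We obtain $Y^*\in\cY$ that contains $Y$ and satisfies $\gamma p_{Y^*}=p_{Y^*}$. By \eqref{eq.unique}, $\gamma^mY^*\in O$ for every good $m$.

\smallskip
\emph{Step 2: the motion of $Y^*$.} In the space \eqref{eq.quotient} of $Y^*$, the set $\langle\gamma\rangle ZY^*$ is open and closed among the $\Gamma_*$-fixed points. Let $\tilde Z$ be the universal cover of $Z$, and embed its unipotent automorphism $\gamma$ in a unipotent one-parameter group. The suspension of $\gamma$ on $\langle\gamma\rangle ZY^*$ is then a unipotent flow on the quotient of $\tilde Z\rtimes\R$ by a discrete subgroup, as in \cite[\S 3]{Sh}. By Step 1 and Lemma \ref{lem.unipotent}, the sequence $\gamma^nY^*$ equidistributes towards a $\gamma$-ergodic measure $\xi^*$ whose support contains $Y^*$.

A limit of $\frac1N\sum_{n<N}\delta_{\gamma^nY^*}\otimes\gamma^n\nu_Y$ gives a coupling $(Y',y)$ of $\xi^*$ and $\nu$ with $y\in Y'$. Almost surely, $\ol{\Gamma_*y}\subset Y'$ has dimension at least $k=\dim Y'$. By \eqref{eq.components}, $\Gamma_*$ is transitive on the components of $Y'$. Hence $\ol{\Gamma_*y}=Y'$, and so $\xi=\xi^*$.

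It follows that $\nu$ is $\Gamma'$-ergodic and that $x\in Y^*\subset\supp\nu\subset\ol{\Gamma'x}$. By Theorem \ref{thm.invariant}, $\nu$ is the homogeneous measure on $\ol{\Gamma'x}$. In particular, it does not depend on the subsequence.
\end{proof}

\subsection{Orbit closures}

\begin{proof}[Proof of Theorem \ref{thm.closure}]
Let $\mathcal T=\{y\in X:\ol{\Gamma y}=\ol{\Gamma x}\}$. It suffices to find a $\Gamma$-invariant probability measure carried by $\mathcal T$. Indeed, almost every ergodic component then has support $\ol{\Gamma x}$, and it is homogeneous by Theorem \ref{thm.invariant}.

We will use the following observation. If $y\in\mathcal T$ and $\ol{\Gamma'y}$ is a $\Gamma'$-ergodic homogeneous subspace for some $\Gamma'<\Gamma$, then its measure is carried by $\mathcal T$. This is because almost every $\Gamma'$-orbit in it is dense.

\smallskip
\emph{Case 1: $\Gamma/\Gamma_*$ is finitely generated.} This quotient is nilpotent, so there is a chain $\Gamma_*=\Gamma^0\lhd\dots\lhd\Gamma^r=\Gamma$ with $\Gamma^i=\langle\Gamma^{i-1},\gamma_i\rangle$. Put $\nu_0=\nu_{\ol{\Gamma_*x}}$. Suppose that $\nu_{i-1}$ is $\Gamma^{i-1}$-invariant and carried by $\mathcal T$. Applying Proposition \ref{prop.cyclic} to its $\Gamma_*$-ergodic components gives
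\[
\frac1N\sum_{n<N}\gamma_i^n\nu_{i-1}\longrightarrow\nu_i:=\int\nu_{\ol{\langle\Gamma_*,\gamma_i\rangle y}}\,d\nu_{i-1}(y).
\]
The left side shows that $\nu_i$ is $\Gamma^i$-invariant, and the right side shows that it is carried by $\mathcal T$. The measure $\nu_r$ is the one we need.

\smallskip
\emph{Case 2: $\Gamma$ is arbitrary.} Choose $\Gamma_*<\Gamma_0<\Gamma$ such that $\Gamma_0/\Gamma_*$ is finitely generated and Zariski dense in $Q$. Its closure in $Q$ is cocompact \cite[Theorem 2.1]{Rag}. By Case 1, $\ol{\Gamma_0x}$ is a $\Gamma_0$-ergodic homogeneous subspace.

Let $\xi_0$ be the $\Gamma_*$-ergodic decomposition of its measure, a $\Gamma_0$-ergodic measure on $\cY$. By Theorem \ref{thm.known}(d), $\xi_0$ lives on a single space \eqref{eq.quotient} with $p$ fixed by $H$. By \S\ref{sec.subspaces} and ergodicity, it is carried by $\cF=\Gamma ZY$ for some $\Gamma_*$-ergodic $Y$. The set $\cF$ is closed in $\cY$ and is a countable union of open $Z$-orbits.

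Let $\mathcal A$ be the closure of the image of $\Gamma$ in $Q\times\operatorname{Homeo}(\cF)$. It is nilpotent, since $\Gamma_*$ maps trivially. We claim that the projection $\mathcal A\to Q$ is proper. Let $\gamma_j\in\Gamma$ have bounded image in $Q$, and let $Y'\in\cF$ be $\Gamma_*$-ergodic. The subspaces $\gamma_j^{\pm1}Y'$ have constant volume, and by Remark \ref{rem.cusps} they all meet one $X_\epsilon$. By Lemma \ref{lem.core}(2), they converge along a subsequence to $\Gamma_*$-ergodic members of $\cF$. Moreover,
\[
\gamma_j\exp(w)Y'=\exp(\gamma_jw)\,\gamma_jY'\qquad(w\in\z),
\]
and the maps $\gamma_j^{\pm1}|_\z$ are bounded. Each $Z$-orbit in $\cF$ contains an ergodic member. So a diagonal subsequence of $\gamma_j^{\pm1}$ converges locally uniformly on $\cF$. This proves the claim, and it also shows that $\mathcal A$ preserves $\Gamma_*$-ergodicity.

Consequently, $\mathcal A$ is locally compact and the closure $\mathcal A_0$ of the image of $\Gamma_0$ is cocompact in it. Since $\mathcal A$ is nilpotent, $\mathcal A/\mathcal A_0$ has an invariant probability measure $da$. The measure
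\[
\nu=\int_{\mathcal A/\mathcal A_0}\int_{\cF}\nu_{aY'}\,d\xi_0(Y')\,da
\]
is $\Gamma$-invariant. For $\xi_0$-almost every $Y'$ and every $a\in\mathcal A$, the subspace $aY'$ is $\Gamma_*$-ergodic. Since $a^{\pm1}$ are limits of elements of $\Gamma$, we also have $\ol{\Gamma aY'}=\ol{\Gamma Y'}=\ol{\Gamma x}$ in $X$. Hence $\nu(\mathcal T)=1$.
\end{proof}

\end{document}
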